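# Common stabilizations of genus $p+q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ and $G$ be Heegaard splittings of genera $p$ and $q$ of a closed orientable 3-manifold. We prove that their stabilizations of genus $p+q$ are isotopic, unless both are amalgamations along incompressible surfaces. This proves the conjectured bound $p+q$ on the stable genus for all non-Haken manifolds, and more generally whenever there is no incompressible surface of genus less than $p+q$. In that generality the bound is attained.

## 1. Introduction

Let $M$ be a closed, connected, orientable 3-manifold. A Heegaard splitting of $M$ is a cooriented Heegaard surface, and isotopies must preserve coorientations. Upper bounds for this equivalence relation also hold for unoriented isotopy. Write $F^{(n)}$ for the stabilization of $F$ of genus $n$. The *stable genus* of $F$ and $G$ is the least $n$ for which $F^{(n)}$ and $G^{(n)}$ are isotopic. It is finite by the Reidemeister–Singer theorem.

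For splittings of genera $p\ge q\geq 1$, the following upper bounds are known.

* Rubinstein and Scharlemann [RS] proved $5p+8q-9$ for non-Haken $M$.
* Johnson [J1] proved $(p+q+c)/2$, where $c$ counts certain inflection points and cusps in the graphic of two Morse functions. Takao [Ta] proved $p+q+c'/4$, where $c'$ is the number of cusps. Both $c$ and $c'$ depend on the functions chosen.
* Johnson's preprint [J3] gives $\frac32p+2q-1$ for all $M$. To my knowledge this is the best bound in terms of $p$ and $q$, even for non-Haken manifolds.

Hass, Thompson and Thurston [HTT] found examples with $p=q$ and stable genus $p+q$; see also [J2]. The conjecture that $p+q$ is always an upper bound is stated in [Ta, Conjecture 5]. We prove the following.

**Theorem 1.** *Let $F$ and $G$ be Heegaard splittings of $M$ of genera $p$ and $q$. Then either $F^{(p+q)}$ and $G^{(p+q)}$ are isotopic, or each of them is an amalgamation along an incompressible surface.*

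**Corollary 2.** *Suppose $p\ge q$, and let $h$ be the Heegaard genus of $M$. If $M$ contains no incompressible surface of genus less than $p+h$, for instance if $M$ is non-Haken, then the stable genus of $F$ and $G$ is at most*
$$p+h\le p+q .$$
*For every $p\ge2$ there are examples satisfying this hypothesis with $p=q=h$ and stable genus exactly $2p$.*

Under this hypothesis, the number $c$ in [J1] can therefore be replaced by $p+q$. Two splittings of genus $p$ need at most $p$ stabilizations, compared with $\frac52p-1$ from [J3]. I do not prove the conjecture in the case left open by Theorem 1, where both stabilizations are amalgamations along incompressible surfaces.

The proof has two parts. In §3 we construct a $\mathbb Z/2$-valued invariant $\omega$ of all surfaces in $M$ of genus at most $p+q$. It is additive under amalgamation and detects one stabilization class. In §§4–5 we prove $\omega(F)=\omega(G)$, using the regions $\{f\le s\}\cap\{g\le t\}$ defined by Morse functions for $F$ and $G$. Their boundaries can have large genus, but they compress outward to surfaces of controlled genus.

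The use of a pair of functions follows [RS, J1]. Moving compressions between the pieces of a decomposition goes back to Casson and Gordon [CG], and is used in a similar way in [J2]. The construction of $\omega$ is motivated by Bachman's work on sequences of generalized Heegaard splittings [Ba].

## 2. Standard tools

Surfaces in 3-manifolds are closed, embedded and cooriented unless described otherwise. Corners are rounded when necessary.

A *surgery disc* for a surface $T$ is a disc $D$ with $D\cap T=\partial D$. It is a *compressing disc* if $\partial D$ is essential in $T$. The result of surgery is written $T_D$. An *incompressible surface* is nonempty, has no sphere components and has no compressing disc. Its components are $\pi_1$-injective.

A *descendant* of a connected surface is a connected surface obtained from it by finitely many (possibly no) isotopies, surgeries and passages to a component. These operations do not increase genus.

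Compression bodies $C$ may have spheres in $\partial_-C$. The *trivial splitting* of $C$ is a surface parallel to $\partial_+C$. A *block* $(P,\Sigma)$ is a compact connected orientable 3-manifold with a cooriented Heegaard surface. Components of $\partial P$ on the negative side of $\Sigma$ are cooriented inward, and the others outward.

A *decomposition* of $P$ is a surface $\mathcal T\subset\operatorname{int}P$ cutting $P$ into blocks $(P_i,\Sigma_i)$, numbered so that each component of $\mathcal T$ points out of some $P_i$ and into some $P_j$ with $i<j$. Reordering the resulting handles by index gives a Heegaard surface $\Sigma$ of $P$, the *amalgamation along $\mathcal T$* [Su].

We use the following facts.

**(2.1) Amalgamation.** The amalgamation is well defined up to isotopy and may be performed in stages [La, Proposition 3.1], [Ba, §7]. By construction, stabilizing one $\Sigma_i$ stabilizes $\Sigma$. Each $\Sigma_i$, and each component of $\mathcal T\cup\partial P$, is a sphere or a descendant of $\Sigma$.

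**(2.2) Enlarging a block.** Glue a compression body $C$ along $\partial_+C$ to a boundary component of $(P,\Sigma)$. Then $\Sigma$ is a Heegaard surface of $P\cup C$, and it is the amalgamation of $\Sigma$ with the trivial splitting of $C$.

**(2.3) The strong Haken theorem** [Sc, §1]. Given disjoint properly embedded discs and spheres in a block $(P,\Sigma)$, one can isotope $\Sigma$ to meet each of them in at most one circle, so that the annuli cut from the discs are vertical in the compression bodies. A compressing disc for $\partial P$ necessarily meets $\Sigma$.

Suppose a disc $\Delta$, with boundary on a component $S$ of $\partial P$, meets $\Sigma$ in one circle in this way. Let $Q$ be a thin regular neighbourhood of $S\cup\Delta$, and put $P_\Delta=\overline{P\setminus Q}$. Surgery of $\Sigma$ along the subdisc of $\Delta$ gives a splitting $\Sigma_\Delta$ of the one or two components of $P_\Delta$. The surface $\Sigma$ is the amalgamation along $S_\Delta$ of $\Sigma_\Delta$ and the trivial splitting of $Q$. Conversely, every splitting of $P_\Delta$ with this amalgamation arises in this way, since amalgamating just adds a tube through $\Delta$.

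If $\Delta$ is a compressing disc, we call $(\Delta,\Sigma_\Delta)$ a *reduction*. Each component of $\Sigma_\Delta$ then has smaller genus than $\Sigma$.

**(2.4) Standard splittings.** Every splitting of $S^3$ or of a ball is a stabilization of the genus zero splitting [Wa]. Every splitting of $S\times I$ that separates its two boundary components is a stabilization of $S\times\{\frac12\}$ [ST].

**(2.5) Maximal compression** [Bo1, §2], [CG]. Let $Y$ be compact and irreducible, and let $R\subset\partial Y$ be a compact subsurface, possibly with boundary. Compress $R$ into $Y$ as far as possible, and fill in the resulting spheres with balls. The resulting surface, and the compression body between it and $R$, are unique up to isotopy.

**(2.6) Re-embedding** [Fo]. A compact connected 3-dimensional submanifold of $S^3$ can be re-embedded so that its complement is a union of handlebodies.

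**(2.7) A single 1-handle.** Let $C$ be a collar of a surface together with one 1-handle, with cocore $D$. If the feet lie on the same component, $\partial D$ is, up to isotopy, the only nonseparating curve in $\partial_+C$ bounding a disc in $C$. If they lie on different components of positive genus, it is the only essential curve bounding a disc. This is a standard outermost arc argument.

## 3. An additive invariant of surfaces

In §§3–5, $M$ is irreducible and is not $S^3$. Let $X$ be either $M$ or the interior of a handlebody $V\subset M$. A Heegaard surface of $M$ does not lie in a ball: the boundary of that ball would bound a second ball inside one of the handlebodies.

Call a connected surface $\Sigma\subset M$ *obstructed* if $M\setminus\Sigma$ contains a connected surface that is nonseparating in $M$, or if some component of $M$ cut along $\Sigma$ does not embed in $S^3$. Nonseparating surfaces are obstructed. Heegaard surfaces are not.

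**Lemma 3.** *Descendants of a surface lying in a ball in $X$ lie in balls in $X$. Descendants of an obstructed surface are obstructed.*

*Proof.* Let $D$ be a surgery disc for $\Sigma$.

Suppose $\Sigma$ lies in a ball $B$, chosen with $|\partial B\cap D|$ minimal. If this number is positive, an innermost subdisc $d\subset D$ surgers $\partial B$ into two spheres, each meeting $D$ in fewer circles. If $d\subset B$, one of them bounds a ball containing $\Sigma$. Otherwise one of them bounds a ball containing $B$, because $X$ is irreducible and is not $S^3$. Both cases contradict minimality. So $D\subset B$, and $\Sigma_D\subset B$.

Suppose a nonseparating surface misses $\Sigma$. Surger it along subdiscs of $D$ until it also misses $D$. Its homology class is unchanged, so it still has a nonseparating component, and this misses $\Sigma_D$.

Finally, suppose a complementary component $Y$ does not embed in $S^3$. We may assume $D\subset Y$. Let $Y'$ be $Y$ cut along $D$. If some component of $Y'$ does not embed in $S^3$, we are done. Otherwise $Y'$ is connected and the two copies of $D$ lie on different components of $\partial Y'$, since in every other case the 1-handle can be restored inside $S^3$. A push-off of one of these two components is nonseparating and misses $\Sigma_D$. ∎

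Let $n\le\infty$. Consider a $\mathbb Z/2$-valued function $\omega$ on isotopy classes of connected surfaces in $X$ of genus at most $n$. Extend it to disconnected surfaces by summing over components. Call it *additive* if it vanishes on surfaces lying in balls, is unchanged by stabilization, and satisfies
$$\omega(\Sigma)=\sum_i\omega(\Sigma_i)+\omega(\mathcal T)\tag{1}$$
for every decomposition of a submanifold $P\subset X$ whose amalgamation $\Sigma$ has genus at most $n$.

If $D$ and $E$ are disjoint surgery discs on opposite sides of $T$, then an additive function satisfies
$$\omega(T)+\omega(T_D)=\omega(T_E)+\omega(T_{DE}).\tag{2}$$
For connected $T$, this is (1) in a regular neighbourhood of $T\cup D\cup E$, where $T$ is the amalgamation of $T_D$ and $T_E$ along $T_{DE}$. The disconnected case follows by summing over components.

**Proposition 4.** *Let $H$ be a splitting of $M$ of genus at most $N$ such that $H^{(N)}$ is not an amalgamation along an incompressible surface.*

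*(a) There is an additive function $\omega$ on surfaces in $M$ of genus at most $N$ that vanishes on obstructed surfaces, and whose value on a Heegaard surface $\Sigma$ of $M$ is $1$ exactly when $\Sigma^{(N)}$ is isotopic to $H^{(N)}$.*

*(b) For every handlebody $V\subset M$ there is an additive function $\omega_V$ on surfaces of all genera in $\operatorname{int}V$ that agrees with $\omega$ in genus at most $N$.*

*Proof.* We run one construction twice: first for $(X,n)=(M,N)$, then for $(X,n)=(\operatorname{int}V,\infty)$. It uses initial values $\beta$. In the first case $\beta=0$. In the second, $\beta$ is the function from (a) in genus at most $N$, and is zero in higher genus. In both cases we write $\omega$ for the function being constructed.

**Definition of $\omega$.** If a connected surface $\Sigma$ does not lie in a ball, then $X$ cut along $\Sigma$ is irreducible. Maximal compression on both sides gives a block $(P(\Sigma),\Sigma)$. By (2.5), it is the unique block with Heegaard surface $\Sigma$, up to isotopy, whose boundary has no spheres and no compressing disc outside the block.

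Define $\omega$ by induction on genus, using the first applicable rule.

1. If $\Sigma$ lies in a ball, put $\omega(\Sigma)=0$.
2. If $\Sigma$ compresses on at most one side, put $\omega(\Sigma)=\beta(\Sigma)$.
3. If $\partial P(\Sigma)$ has no compressing disc in $P(\Sigma)$, put $\omega(\Sigma)=1$ when $P(\Sigma)=M$ and $\Sigma^{(N)}$ is isotopic to $H^{(N)}$, and put $\omega(\Sigma)=0$ otherwise.
4. Otherwise choose, once for each isotopy class, a reduction $(\Delta,\Sigma_\Delta)$ of $(P(\Sigma),\Sigma)$. With $S$ the boundary component containing $\partial\Delta$, put
$$\omega(\Sigma)=\omega(\Sigma_\Delta)+\omega(S)+\omega(S_\Delta).\tag{3}$$

In rule 4, all components on the right are descendants of $\Sigma$ of smaller genus. So the definition makes sense. For $X=M$, Lemma 3 shows inductively that $\omega$ vanishes on obstructed surfaces. Its values on Heegaard surfaces are as required.

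**The induction.** For a surface $T$, let $\mu(T)$ be the list of the positive genera of its components, in nonincreasing order. Order these lists lexicographically. This is a well-ordering, and replacing an entry by finitely many smaller entries decreases a list.

We prove three statements by induction on $\mu$. All blocks lie in $X$, and all splittings have genus at most $n$.

* $\mathrm{Red}(\mu)$: equation (3) holds for every reduction of every block $(P,\Sigma)$ with $\mu(\partial P)=\mu$.
* $\mathrm{St}(\mu)$: stabilizing the splitting of such a block does not change $\omega$.
* $\mathrm{Am}(\mu)$: equation (1) holds whenever $\mu(\partial P\cup\mathcal T)=\mu$.

Assume all three hold below $\mu$. We prove them at $\mu$ in the order listed. If $\Sigma$ lies in a ball, every term vanishes by Lemma 3. So assume it does not. Then every sphere in $\partial P$ bounds a ball outside $P$, and by (2.2) we may add these balls to $P$.

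**Proof of $\mathrm{Red}(\mu)$.** First suppose that $\partial P$ has a compressing disc $E$ outside $P$. Let $\widehat P$ be $P$ together with a 2-handle along $E$. If $\partial E\not\subset S$, apply $\mathrm{Red}$ to $\widehat P$, which has smaller complexity.

If $\partial E\subset S$, decompose $\widehat P$ along $S_\Delta$. The pieces are $P_\Delta$, split by $\Sigma_\Delta$, and the union of $Q$ with the 2-handle, split by a copy of $S$. The amalgamation is $\Sigma$. Since $S$ has been replaced by $S_E$ and $S_\Delta$, this decomposition has complexity less than $\mu$. Equation (1) for it is exactly (3).

We may therefore assume $P=P(\Sigma)$. It suffices to show that the right side of (3) is the same for all reductions. Indeed, under rule 4 one reduction satisfies (3) by definition. Under rule 2, $P$ is a compression body and $\Sigma$ is parallel to $S$, so some reduction has $\Sigma_\Delta$ parallel to $S_\Delta$ and satisfies (3). Under rule 3 there are no reductions.

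*Independence of $\Sigma_\Delta$ for fixed $\Delta$.* Let $P'$ be a component of $P_\Delta$, and let $\Sigma'_1,\Sigma'_2$ be its splittings in two reductions along $\Delta$. We show that $\omega(\Sigma_1')=\omega(\Sigma_2')$. There are four cases.

(i) *The curve $\partial\Delta$ separates $S$, but $\Delta$ does not separate $P$.* Then the components of $S_\Delta$ are nonseparating in $X$. So $X=M$, both $\Sigma'_j$ are obstructed, and both values are zero.

(ii) *The manifold $P_\Delta$ has a second component $P''$, which does not embed in $S^3$.* Again $X=M$ and both $\Sigma'_j$ are obstructed.

(iii) *The curve $\partial\Delta$ does not separate $S$.* Attach an abstract 2-handle to $P$ along a curve in $S$ meeting $\partial\Delta$ once. Call the result $P^\sharp$. The 2-handle cancels the 1-handle of $Q$, so $P^\sharp$ is $P'$ together with a collar $K$ of $S_\Delta$.

(iv) *The second component $P''$ embeds in $S^3$.* Write $S_\Delta=S'\sqcup S''$ with $S''\subset\partial P''$. By (2.6), filling the boundary components of $P''$ with suitable handlebodies gives $S^3$. Attach an abstract 2-handle to $P$ along $\partial\Delta$. Then attach those handlebodies along the new copy of $S''$ and along $\partial P''\setminus S''$. The result is $P^\sharp=P'\cup K$, where $K\cong(S'\times I)\,\#\,S^3$ is again a collar.

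In (iii) and (iv), the manifold $P^\sharp$ does not depend on $j$. By (2.2), $\Sigma$ is a Heegaard surface of $P^\sharp$. For each $j$ it is the amalgamation of $\Sigma'_j$ with a splitting of $K$ that separates the two boundary components of $K$. By (2.4), it is a stabilization of $\Sigma'_j$. Removing the collar, we see that $\Sigma'_1$ and $\Sigma'_2$ have a common stabilization in $P'$ of genus $\operatorname{genus}(\Sigma)\le n$. Since $\mu(\partial P')<\mu$, the statement $\mathrm{St}$ gives $\omega(\Sigma'_1)=\omega(\Sigma'_2)$.

*Independence of $\Delta$.* The right side of (3) equals $\omega(\partial P)+e(\Delta)$, where
$$e(\Delta)=\omega(\Sigma_\Delta)+\omega(\partial P_\Delta).$$
If $\Delta_1,\Delta_2$ are disjoint compressing discs, apply (2.3) to both at once. We claim that
$$e(\Delta_1)=\omega(\Sigma_{\Delta_1\Delta_2})+\omega(\partial P_{\Delta_1\Delta_2}).$$
If $\partial\Delta_2$ is essential in $\partial P_{\Delta_1}$, this is $\mathrm{Red}$ at smaller complexity. Otherwise both discs have boundary on the same component $S$. The decomposition in (2.3) for the second cut then has complexity less than $\mu$, since $S$ has been replaced by surfaces of smaller genus. The claim is $\mathrm{Am}$ for this decomposition. By symmetry, $e(\Delta_1)=e(\Delta_2)$.

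If $\Delta_1$ and $\Delta_2$ intersect, surger $\Delta_1$ along an innermost or outermost subdisc of $\Delta_2$. This gives a compressing disc that is disjoint from $\Delta_1$ and meets $\Delta_2$ in fewer components. Induction on the number of components shows that $e$ is constant.

**Proof of $\mathrm{St}(\mu)$.** If $\partial P$ compresses outside $P$, enlarge $P$ by a 2-handle and use induction. If it compresses inside $P$, choose a reduction of $\Sigma$. Stabilizing a component of $\Sigma_\Delta$ gives a reduction of the stabilized surface. Now apply $\mathrm{Red}(\mu)$, and $\mathrm{St}$ at smaller complexity.

In the remaining case $\partial P$ is empty or incompressible, so $X=M$. The block $P$ is the maximal block of both surfaces, and rules 2 and 3 give them the same value.

**Proof of $\mathrm{Am}(\mu)$.** Suppose first that $\partial P\cup\mathcal T$ has a compressing disc $\Delta$, with boundary on a component $S$.

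* If $\Delta$ lies outside $P$, enlarge the adjacent block by a 2-handle. No term of (1) changes, and the complexity decreases.
* If $\Delta\subset P_i$ and $S\subset\partial P$, reduce $\Sigma_i$ along $\Delta$. Amalgamating the resulting blocks of $P_\Delta$ gives a reduction of $\Sigma$, by (2.1). By $\mathrm{Red}$ for $P$ and for $P_i$, both sides of (1) change by $\omega(S)+\omega(S_\Delta)$. Equation (1) holds in each component of $P_\Delta$ by induction.
* If $\Delta\subset P_i$ and $S\subset\mathcal T$, reduce $\Sigma_i$ along $\Delta$ and transfer $Q$ to the block on the other side of $S$. By (2.1) and (2.2), neither the amalgamation nor the Heegaard surface of that other block changes. In $\mathcal T$, the component $S$ is replaced by $S_\Delta$. By $\mathrm{Red}$ for $P_i$, the right side of (1) is unchanged, and the complexity has decreased.

Each use of $\mathrm{Red}$ here is at complexity at most $\mu$.

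Now suppose there is no such disc. Then all nonsphere components of $\partial P\cup\mathcal T$ are incompressible in $X$, so none lies in a ball. If $\mathcal T$ contains spheres, an innermost one therefore bounds a ball that is one of the blocks. Amalgamate this ball with its only neighbour. By (2.4), this just stabilizes the neighbour's splitting some number of times. By $\mathrm{St}$ at complexity at most $\mu$, the right side of (1) is unchanged. So we may assume that there are no spheres.

If $\mathcal T$ is empty, there is nothing to prove. Otherwise $X=M$, and every $P_i$ has nonempty incompressible boundary. Rules 2 and 3 show that the right side of (1) is zero. They also give $\omega(\Sigma)=0$ if $\partial P\neq\emptyset$. If $P=M$, then $\Sigma^{(N)}$ is an amalgamation along the incompressible surface $\mathcal T$. It is therefore not isotopic to $H^{(N)}$, and again $\omega(\Sigma)=0$.

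This completes the induction and proves additivity.

It remains to check the agreement in (b), which we do by induction on genus. It is immediate under rules 1 and 2. Rule 3 never applies in a handlebody. Under rule 4 it holds because the function from (a) also satisfies (3). ∎

## 4. The weight of a 1-handle

Fix $\omega$ as in Proposition 4. Let $Z\subset M$ be a compact 3-dimensional submanifold, with boundary cooriented outward. Let $D$ be a properly embedded disc in $Z$, regarded as the cocore of a 1-handle.

An *outer system* for $(Z,D)$ is a family $\mathcal E$ of disjoint properly embedded discs in $M\setminus\operatorname{int}Z$ that miss $\partial D$. It is *small* if the component $T$ of $(\partial Z)_{\mathcal E}$ containing $\partial D$ has genus at most $N$. If a small outer system exists, define the *weight*
$$\delta(Z,D)=\omega(T)+\omega(T_D).$$

**Lemma 5.** *The weight is independent of the small outer system. It depends only on the isotopy class of $(S,\partial D)$, where $S$ is the component of $\partial Z$ containing $\partial D$. It is zero if $\partial D$ is inessential.*

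*Proof.* If $S$ lies in a ball or is nonseparating, then $\omega$ vanishes on all its descendants of genus at most $N$, by Lemma 3. The weight is then zero.

Otherwise $S$ separates $M$ into two irreducible manifolds. In particular, $\partial D$ determines $D$ up to isotopy. If $\partial D$ is inessential, then $T_D$ is a copy of $T$ together with a sphere, so the weight is zero.

Continue the surgeries of $\mathcal E$ on $S$ to a maximal compression, on the positive side, of the complement of an annulus around $\partial D$. By (2), each further surgery preserves $\omega(T)+\omega(T_D)$; a component that splits off and misses $\partial D$ is counted twice and cancels. By (2.5), the final component containing $\partial D$ depends only on $(S,\partial D)$. ∎

## 5. Comparing two splittings

**Proposition 6.** *Let $F,G$ be splittings of $M$ of genera $p\ge2$ and $q\ge1$. Let $\omega$ be as in Proposition 4 with $N=p+q$. Then $\omega(F)=\omega(G)$.*

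The proof occupies this section.

### 5.1. The grid

Choose a Morse function $f$ with one minimum and one maximum, whose critical values are distinct and ordered by index, and whose middle level, cooriented upward, is $F$. Its nonempty regular levels are connected and have genus at most $p$. If a level has genus $p$, its sublevel set is a handlebody. Choose $g$ in the same way for $G$. Perturb the pair to be generic; in particular $(f,g):M\to\mathbb R^2$ has only folds and cusps, as in [J1]. Put
$$Z(s,t)=\{f\le s\}\cap\{g\le t\}.$$

A *negative tangency* is a point where $df=\lambda\,dg\ne0$ with $\lambda<0$. The *grid* is the union of the following subsets of the plane:

* the image of the negative tangencies, which consists of arcs of negative slope;
* the rays $\{f(x)\}\times[g(x),\infty)$, for critical points $x$ of $f$;
* the rays $[f(x),\infty)\times\{g(x)\}$, for critical points $x$ of $g$.

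This is the Pareto grid of two-function Morse theory [AB, BK]. We recall its properties.

By genericity it is a finite graph, with some unbounded edges. Its vertices are transverse double crossings, cusps, and images of critical points of $f$ or $g$. The last two kinds have valence two. For example, near a critical point of $f$ the solutions of $df=\lambda\,dg$ form an arc parametrized by $\lambda$. The two edges are the image of the half $\lambda<0$ and the vertical ray.

Off the grid, the differentials of the active constraints at each point of $\partial Z(s,t)$ are positive on a common vector. A partition of unity then gives an outward vector field, so $Z(s,t)$ changes only by isotopy.

Crossing an edge upward or to the right attaches one handle, near the corresponding point of $M$. On a ray this is ordinary Morse theory. At a negative fold, the local model is
$$\{\varphi(x,y)\le z\le\tau\},\tag{4}$$
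where $\varphi$ is a nondegenerate quadratic form and $\tau$ increases through zero. The index of the handle is that of $\varphi$. At a double crossing the two handles are disjoint.

Along an edge of index one, the pair $(Z,D)$ consisting of the region just after the attachment and the cocore is constant up to isotopy. We will give this edge the weight $\delta(Z,D)$, and give all other edges weight zero. First we must find small outer systems.

### 5.2. A genus estimate

Choose $(s,t)$ generic and just beyond an edge of index one, or just beyond a crossing of two such edges. Write
$$Z=Z(s,t),\qquad A=f^{-1}(s),\qquad B=g^{-1}(t),\qquad \Gamma=A\cap B.$$
Then $\partial Z$ is the union of $A\cap Z$ and $B\cap Z$ along the circles $\Gamma$.

Let $\mathcal D$ consist of one or two of the cocores just created. If a cocore comes from a ray, its boundary misses $\Gamma$. Otherwise it is the slice $x=0$ in (4) with $\varphi=y^2-x^2$, and its boundary crosses $\Gamma$ exactly twice. Let $k\le2$ be the number of cocores in $\mathcal D$ of the second kind.

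Let $K\subset\partial Z$ be a thin regular neighbourhood of the union of $\Gamma$ and these $k$ curves. Then $\chi(K)=-2k$, and every component of $K$ has $\chi\le0$. The closure of $\partial Z\setminus K$ consists of subsurfaces $A'\subset A$ and $B'\subset B$.

Let $\mathcal C$ consist of the components of $\partial A'$ that are inessential in $A$ and the components of $\partial B'$ that are inessential in $B$. Both $A$ and $B$ lie in $M\setminus\operatorname{int}Z$, so these curves are null-homotopic there. By Dehn's lemma and an innermost circle argument, they bound disjoint properly embedded discs there. These discs miss $\partial\mathcal D$. We call them a *basic system* $\mathcal E$ for $\mathcal D$.

Put $x(A)=\max(0,-\chi(A))$, and define $x(B)$ likewise. Thus $x(A)+x(B)\le 2N-4$.

**Lemma 7.** *Every component $T$ of $(\partial Z)_{\mathcal E}$ satisfies*
$$-\chi(T)\le x(A)+x(B)+2k.\tag{5}$$
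*In particular, $T$ has genus at most $N$ if $k\le1$. If $k=2$, then all components have genus at most $N$ after a further surgery along either disc of $\mathcal D$.*

*Proof.* Let $R$ be a component of $A'$. If all its boundary curves belong to $\mathcal C$, it is capped off to a closed component of genus at most that of $A$. This component satisfies (5) and has genus at most $N$.

Otherwise $R$ contains a curve essential in $A$. Each inessential boundary curve of $R$ then bounds a disc in $A$ on the side away from $R$. Add these discs to obtain $\widehat R\subset A$. The surfaces $\widehat R$ are pairwise disjoint and have essential boundary. Hence
$$\chi(\widehat R)\le0,\qquad \sum_R-\chi(\widehat R)\le x(A).\tag{6}$$
The same statements hold for $B'$.

Every remaining component $T$ is a union, along circles, of components of $K$, copies of distinct surfaces $\widehat R$ from $A$ and $B$, and discs. Adding Euler characteristics gives (5).

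If $k=2$, surgery along one cocore replaces $K$ by a regular neighbourhood of a union of circles with just two crossing points. This has Euler characteristic $-2$, and all its components have $\chi\le0$. The same count therefore applies with $k=1$. ∎

Taking $\mathcal D$ to be a single cocore shows that every edge has a well-defined weight.

### 5.3. The weights at each vertex sum to zero

**Vertices of valence two.** Take a small rectangle about the vertex whose boundary crosses each edge once. The two boundary paths from its lower left corner to its upper right corner give two handle decompositions of the same cobordism $C$. Together they have two handles.

Suppose each path has one handle. The relative homology of $C$ shows that the indices agree. If the index is one, then by (2.7) the boundaries of the two cocores are isotopic or are both inessential. The two weights agree by Lemma 5.

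Suppose instead that one path has both handles. Then $C$ is a product, so by homology the handles have indices $i$ and $i+1$, in that order.

* If $i=2$, both weights are zero by definition.
* If $i=0$, the 1-handle has exactly one foot on the new ball. Its cocore has inessential boundary, so its weight is zero.
* If $i=1$, the intermediate surface is a single stabilization of the product splitting, by (2.4). By (2.7), the cocore boundary is the meridian of the stabilizing handle. An outer disc cuts off an unknotted torus that contains this curve and lies in a ball. So the weight is zero.

**Crossings with at most one 1-handle.** If there is no 1-handle, all weights are zero. Otherwise the two relevant weights are $\delta(Z,D)$ and $\delta(Z',D)$, where $Z'$ is obtained from $Z$ by attaching a handle of index $0$, $2$ or $3$ away from $D$.

A handle of index $0$ or $3$ does not affect the boundary component containing $\partial D$. For a 2-handle, take a small outer system for $(Z',D)$, slide its boundary curves off the two end discs of the handle, and add the core of the handle. This is a small outer system for $(Z,D)$ giving the same surface $T$. In each case the two weights agree.

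**Crossings of two 1-handles.** Use the notation of §5.2 with $\mathcal D=\{D_1,D_2\}$. Let $Z_i$ be $Z$ cut along $D_i$. We must prove
$$\delta(Z,D_1)+\delta(Z_1,D_2)+\delta(Z,D_2)+\delta(Z_2,D_1)=0.\tag{7}$$

Suppose that some outer system missing both discs turns $\partial Z$ into a surface $S$ all of whose components have genus at most $N$. Then the four weights are
$$\omega(S)+\omega(S_{D_1}),\quad \omega(S_{D_1})+\omega(S_{D_1D_2}),\quad \omega(S)+\omega(S_{D_2}),\quad \omega(S_{D_2})+\omega(S_{D_1D_2}),$$
and (7) follows.

By Lemma 7, this settles the case $k\le1$. It also settles the case $\operatorname{genus}(A)<p$, since $p\ge2$ then gives $x(A)\le2p-4$. So assume that $k=2$ and $A$ has genus $p$.

*Case 1: some circle $c\subset\Gamma$ is inessential in $B$ but essential in $A$.* It suffices to improve the bound $2N$ from (5) to $2N-1$. Since $\chi(T)$ is even, every component then has genus at most $N$.

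If the sum in (6) is less than $2p-2$, the improvement already holds. Otherwise the complement in $A$ of those $\widehat R$ with negative Euler characteristic is a union of annuli. The essential curve $c$ misses every $\widehat R$. It is therefore parallel in $A$ to a boundary curve $c'$ of some $\widehat R$ with $\chi(\widehat R)<0$.

Since $c$ bounds a disc in $B$, the curve $c'$ is null-homotopic in $M\setminus\operatorname{int}Z$. Add $c'$ to $\mathcal C$. In the count of Lemma 7, this caps one more boundary curve of $\widehat R$. Its Euler characteristic increases by one and remains nonpositive, which gives the improvement.

*Case 2: every circle of $\Gamma$ that is inessential in $B$ is inessential in $A$.* For small $\varepsilon>0$, the set $V=\{f\le s+\varepsilon\}$ is a handlebody containing $Z$ in its interior. We claim that the basic systems for $\{D_1\}$, $\{D_2\}$ and $\{D_1,D_2\}$ can all be chosen in $\operatorname{int}V$.

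By Dehn's lemma, it suffices to show that their boundary curves are null-homotopic in $A\cup(B\cap Z)$. This is clear for the curves that are inessential in $A$. Let $\gamma\subset (B\cap Z)\setminus\Gamma$ bound a disc $d\subset B$. The part of $d$ outside the outermost circles of $d\cap\Gamma$ lies in $B\cap Z$. By hypothesis those circles bound discs in $A$. This proves the claim.

By Lemma 7, the basic system for $\{D_i\}$ is small for $(Z,D_i)$, and the basic system for $\{D_1,D_2\}$ is small for both $(Z_1,D_2)$ and $(Z_2,D_1)$. So each of the four pairs $(Z',D)$ in (7) has a small outer system in $\operatorname{int}V$. Therefore
$$\delta(Z',D)=\omega_V(T)+\omega_V(T_D)=\omega_V(\partial Z')+\omega_V\big((\partial Z')_D\big).$$
The first equality is Proposition 4(b). The second is a repeated application of (2) to $\omega_V$, which has no genus restriction. The four expressions cancel, proving (7).

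### 5.4. Proof of Proposition 6

Add the relations at all vertices. Each bounded edge is counted twice, so the weights of the unbounded edges sum to zero.

On the vertical unbounded edges we may take $t>\max g$, so that $Z(s,t)=\{f\le s\}$. Here the empty outer system is small. The weights of the $p$ successive 1-handles of $f$ telescope to $\omega(F)+\omega(S^2)=\omega(F)$. Likewise the horizontal unbounded edges contribute $\omega(G)$. Hence $\omega(F)+\omega(G)=0$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Put $N=p+q$ and assume $p\ge q$.

*Irreducible manifolds.* The case $M=S^3$ follows from (2.4), so assume $M\neq S^3$. Then $q\ge1$.

If $p=q=1$, then $M$ is a lens space, and its Heegaard torus is unique up to unoriented isotopy [Bo2]. The two coorientations of any splitting of genus $p$ have a common stabilization of genus $2p$, obtained by tubing together two parallel copies (see [HTT, J2]). This settles the case $p=1$.

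Now let $p\geq2$. Suppose that for some $H\in\{F,G\}$, the splitting $H^{(N)}$ is not an amalgamation along an incompressible surface. Proposition 4 gives $\omega$ with $\omega(H)=1$. Proposition 6 gives $\omega(F)=\omega(G)=1$. So $F^{(N)}$ and $G^{(N)}$ are both isotopic to $H^{(N)}$.

*Reducible manifolds.* Choose disjoint essential spheres cutting $M$ into a punctured 3-sphere $M_0^\circ$ and once-punctured irreducible manifolds $M_i^\circ$, $i\ge1$. Let $M_i$ be the closed manifolds obtained by filling the punctures, and let $r$ be the number of $S^1\times S^2$ summands of $M$.

By (2.3), we can isotope $F$ to meet each sphere in one circle. Then $F$ is an amalgamation of splittings $F_i$ of the $M_i^\circ$, with all punctures on the positive side, and genus zero splittings of the neighbourhoods of the spheres. The same holds for $G$, with splittings $G_i$. Their genera satisfy
$$p=r+\sum p_i,\qquad q=r+\sum q_i .$$
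Two such splittings of $M_i^\circ$ are isotopic whenever they are isotopic in $M_i$. Indeed, each is determined by a spine of its negative handlebody, and an isotopy of a graph can be made to miss the punctures.

Apply the irreducible case to each pair $F_i,G_i$. If the first alternative holds for every $i$, amalgamation gives a common stabilization of $F$ and $G$ of genus $r+\sum(p_i+q_i)\le N$.

Otherwise, for some $i\geq 1$, both $F_i^{(p_i+q_i)}$ and $G_i^{(p_i+q_i)}$ are amalgamations along incompressible surfaces in $M_i$. In each of these decompositions, put the puncture on the positive side of the last block, and amalgamate that block with everything outside $M_i^\circ$. The surfaces remain $\pi_1$-injective in $M$. So $F^{(p+q_i)}$ and $G^{(q+p_i)}$ are amalgamations along incompressible surfaces. By (2.1), so are $F^{(N)}$ and $G^{(N)}$. ∎

**Proof of Corollary 2.** Suppose a splitting of genus $n$ is an amalgamation along an incompressible surface. Each component of that surface is a descendant of the Heegaard surface. A Heegaard surface of positive genus is not $\pi_1$-injective, and surgeries along inessential curves cannot make it so. At least one surgery is therefore essential, and the component has genus less than $n$.

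Let $H$ be a splitting of genus $h$. By the preceding paragraph, the second alternative of Theorem 1 is impossible for the pairs $(F,H)$ and $(G,H)$. Hence $F^{(p+h)}$ and $G^{(p+h)}$ are both isotopic to $H^{(p+h)}$.

For sharpness, take a splitting $F$ of genus $p\ge2$ with Hempel distance $d>4p$. Such splittings exist by [He]. By Hartshorn [Ha], every incompressible surface in the manifold has genus at least $d/2>2p$, so the hypothesis holds. Let $G$ be $F$ with the opposite coorientation. By [J2, Theorem 1], the stable genus of $F$ and $G$ is at least $\min(2p,d/2)=2p$. Together with the upper bound $p+h\le 2p$, this gives $h=p$ and stable genus exactly $2p$. ∎
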